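\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pt}{P_{\mathrm{tan}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Leb}{Leb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Equilibrium States for Skew Products without Fiber Expansion}
\author{Claude}
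\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider smooth partially hyperbolic skew products of the two-torus over a linear expanding map, assuming neither expansion nor contraction along the fibers. For a generic such map, we prove that every H\"older potential whose equilibrium states have positive entropy has finitely many ergodic equilibrium states. The potential need not be small, and zero fiber exponents are allowed. For every real-analytic circle extension that is not cohomologous to a product, we prove a Ruelle--Perron--Frobenius theorem for all such potentials and determine the conditional measures along the fibers.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $\TT=\RR/\ZZ$ and fix an integer $N\geq2$. Denote by $\cS$ the space of $C^\infty$ skew products of $\TT^2$ of the form
\[F(x,y)=(Nx,g(x,y)),\qquad 0<|\partial_yg|<N,\]
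with the $C^\infty$ topology. The fiber maps are local diffeomorphisms of the circle, restricted only by being dominated by the base.

Denker and Gordin \cite{DG} used fiberwise transfer operators to describe the equilibrium states of fibred systems with uniformly expanding fibers. Building on Castro and Varandas \cite{CV}, Hemenway \cite{H} extended this description to non-uniformly expanding fibers and almost constant potentials. In both cases the equilibrium state is unique, and it projects to the equilibrium state of a H\"older potential on the base. In this paper we drop both the expansion of the fibers and the smallness of the potential.

The first question is then whether the number of ergodic equilibrium states is finite. For $C^\infty$ surface diffeomorphisms with positive entropy, Buzzi, Crovisier and Sarig \cite{BCS} proved that there are finitely many ergodic measures of maximal entropy. For non-invertible maps positive entropy does not rule out a zero Lyapunov exponent, and $(x,y)\mapsto(Nx,y)$ shows that finiteness can fail. Lima, Obata and Poletti \cite{LOP} and Ghezal \cite{Gh} recover it when $h_{\mathrm{top}}>\log\deg$. Like the hypotheses in \cite{AC,Li,MP}, this condition keeps the center exponent away from zero. Zero exponents have been treated for measures of maximal entropy \cite{RRTU}, for potentials that are constant along the center \cite{CRH,SV}, and for potentials with the Bowen property \cite{CPZ}. A general H\"older potential has none of these features. The closest result to ours is Tsujii's theorem \cite{T05} that a generic partially hyperbolic surface endomorphism has finitely many \emph{physical} measures, whatever their center exponents. We prove its analogue in $\cS$ for equilibrium states.

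Let $P(\varphi)$ be the topological pressure of $\varphi$, and let $P_0(\varphi)=\max_\nu\int\varphi\,d\nu$ over invariant probability measures. The potential is \emph{hyperbolic} if $P_0(\varphi)<P(\varphi)$, or equivalently if all its equilibrium states have positive entropy. This holds, for instance, if $\sup\varphi-\inf\varphi<h_{\mathrm{top}}(F)$. In Section \ref{sec:tan} we define the \emph{tangency pressure} $\Pt(\varphi)\in[P_0(\varphi),P(\varphi)]$. It is the weighted growth rate of sets of preimages of a point whose unstable cones share a line. Our hypothesis is
\begin{equation}\tag{G}\label{G}
\Pt(\varphi)<P(\varphi).
\end{equation}

\begin{mainthm}\label{thm:A}
Let $F\in\cS$ and let $\varphi$ be a H\"older potential satisfying \eqref{G}. Then $\varphi$ has finitely many ergodic equilibrium states.
\end{mainthm}

\begin{mainthm}\label{thm:B}
There is a residual set of $F\in\cS$ for which every hyperbolic continuous potential satisfies \eqref{G}. For these $F$, every hyperbolic H\"older potential has finitely many ergodic equilibrium states.
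\end{mainthm}

When the fiber maps are rotations, every invariant measure has a zero exponent. Here we obtain a complete description without genericity. Write $\LL_\varphi u(z)=\sum_{F\omega=z}e^{\varphi(\omega)}u(\omega)$.

\begin{mainthm}\label{thm:C}
Let $F(x,y)=(Nx,y+\tau(x))$, where $\tau\colon\TT\to\RR$ is real analytic and not cohomologous to a constant. Let $\varphi\in C^\alpha(\TT^2)$ be hyperbolic.
\begin{enumerate}
\item There are a H\"older function $h>0$, a probability measure $\nu$, and constants $C>0$ and $\theta<1$ such that
\[\Big\|e^{-kP(\varphi)}\LL_\varphi^ku-h\int u\,d\nu\Big\|_\infty\leq C\theta^k\|u\|_{C^\alpha}\quad\text{for all }u\in C^\alpha,\ k\geq0.\]
\item The measure $\mu=h\nu$ is the unique equilibrium state for $\varphi$. It has exponential decay of correlations for H\"older observables.
\item Let $\hat\mu$ be the projection of $\mu$ to the base. If $\varphi$ is cohomologous to a function of $x$, then $\mu=\hat\mu\times\Leb$. Otherwise the conditional measures of $\mu$ on the fibers have finite support, and $\hat\mu$ is not the equilibrium state of any H\"older potential.
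\end{enumerate}
\end{mainthm}

Thus uniqueness survives the total loss of fiber expansion, while the description of $\hat\mu$ in \cite{DG,H} does not. Outside the setting of Theorem \ref{thm:C} we make no claim about rates of mixing. We also do not decide whether a generic $F$ can have an equilibrium state with zero exponent and positive entropy.

Section \ref{sec:setting} contains the definitions, the results we quote, and an explicit family satisfying \eqref{G}. In Section \ref{sec:qc} we show that \eqref{G} bounds the essential spectral radius of a transfer operator acting on half-densities along the fibers. The cancellation comes from a fractal uncertainty principle, which adapts the method of Dyatlov and Jin \cite{DJ} to measures with no Gibbs property. In Section \ref{sec:finite} we deduce Theorem \ref{thm:A} by showing that many equilibrium states with small exponent force many eigenvalues. Theorems \ref{thm:B} and \ref{thm:C} are proved in Sections \ref{sec:generic} and \ref{sec:circle}.

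\section{Partially Hyperbolic Skew Products}\label{sec:setting}

\subsection{Dynamics of Skew Products}
For $F\in\cS$ write $F^n(x,y)=(N^nx,g_n(x,y))$ and
\[J_n=|\partial_yg_n|,\qquad r_n=N^{-n}J_n,\qquad s_n=N^{-n}\partial_xg_n.\]
Then $DF^n$ sends a line of slope $\sigma$ to a line of slope $s_n\pm r_n\sigma$. In particular,
\begin{equation}\label{eq:slope}
s_n=s_k\circ F^{n-k}\pm (r_k\circ F^{n-k})\,s_{n-k}\qquad(0\leq k\leq n).
\end{equation}
Fix constants $0<\kappa_-<r_1<\kappa_+<1$ with $\kappa_-\leq1/N\leq\kappa_+$. Call $b>0$ \emph{invariant} if $\|\partial_xg\|_\infty+b\|\partial_yg\|_\infty\leq Nb$, so that $DF$ preserves the cone of slopes $[-b,b]$. Fix $B\geq1$ for which this inequality is strict. Then $|s_n|\leq B$ and
\begin{equation}\label{eq:inverse}
\|(DF^n)^{-1}\|\leq N^{-n}+(B+1)/J_n\leq (B+2)/J_n.
\end{equation}
Each backward orbit determines a strong unstable curve. This is the graph of a $B$-Lipschitz function of $x\in\RR$, and it depends continuously on the backward orbit. An ergodic measure $\nu$ has Lyapunov exponents $\log N$ and $\lambda(\nu)=\int\log J_1\,d\nu$.

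We identify a word $w$ of length $n$ with an integer $0\leq w<N^n$. For $x\in[0,1)$ put $x_w=(x+w)/N^n$. These points form the \emph{cylinder} $[w]$ of generation $n$. With $S_n\varphi=\sum_{i<n}\varphi\circ F^i$, let
\[q(w)=\sup_{[w]\times\TT}e^{S_n\varphi},\qquad W_n=\sum_{|w|=n}q(w),\qquad Z_n=\sup_z\sum_{F^n\omega=z}e^{S_n\varphi(\omega)}.\]
Distinct points of $F^{-n}z$ are $(n,\delta)$-separated for a fixed $\delta>0$, and so are points over non-adjacent cylinders. Hence
\begin{equation}\label{eq:ZW}
Z_n,\ W_n\leq e^{nP(\varphi)+o(n)}.
\end{equation}

\subsection{Tangency Pressure}\label{sec:tan}
For $b>0$, $z\in\TT^2$ and $\sigma\in\RR$, define
\[\cT_n^b(z,\sigma)=\{\omega\in F^{-n}z\colon|s_n(\omega)-\sigma|\leq b\,r_n(\omega)\},\qquad
\Theta_n^b=\sup_{z,\sigma}\sum_{\omega\in\cT^b_n(z,\sigma)}e^{S_n\varphi(\omega)}.\]
This is a weighted version of the counts in Tsujii's transversality condition \cite{T05,T08} and in Faure's partial captivity condition \cite{Fa,NTW}.

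\begin{lemma}\label{lem:tan}
The limit $\Pt(\varphi)=\lim\frac1n\log\Theta_n^b$ exists and is independent of $b$. If $b$ is invariant, it equals $\inf\frac1n\log\Theta_n^b$. It is upper semicontinuous in $F$ and $1$-Lipschitz in $\varphi\in C^0$.
\end{lemma}

\begin{proof}
A preimage $\omega$ lies in $\cT^b_n(z,\sigma)$ exactly when the slope $\sigma$ pulls back to a slope in $[-b,b]$ at $\omega$. So $\Theta_n^b$ is submultiplicative for invariant $b$. To compare two values $b,b'$, divide the preimages into $O(n)$ classes on which $r_n$ varies by at most a factor $2$. In each class, $\cT_n^b(z,\sigma)$ is covered by boundedly many sets $\cT_n^{b'}(z,\sigma')$. Thus $\Theta_n^b\leq Cn\Theta_n^{b'}$. Each $\Theta_n^B$ is upper semicontinuous in $F$, because tangency is a closed condition. The dependence on $\varphi$ is clear.
\end{proof}

\begin{example}
Let $g(x,y)=G(y)+a\sin2\pi x$, where $a\neq0$ and $G$ is any smooth local diffeomorphism of $\TT$. Put $\Gamma=\max|G'|$. Then \eqref{G} holds whenever
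\[\sup\varphi-\inf\varphi<\tfrac12\log(N/9\Gamma).\]
Indeed, $b=4\pi|a|/N$ is invariant, and on $\cT_1^b(z,\sigma)$ the value $\cos2\pi x$ lies in an interval of length $4\Gamma/N$. This leaves at most $3\sqrt{\Gamma N}$ of the $N$ base preimages. Hence $\Pt(\varphi)\leq\log(3\sqrt{\Gamma N}\,|\deg G|)+\sup\varphi$, whereas $P(\varphi)\geq\log(N|\deg G|)+\inf\varphi$.
\end{example}

\subsection{Known Results on Equilibrium States}
Equilibrium states exist for $C^\infty$ maps by Newhouse \cite{N}. We use three further facts about an ergodic measure $\nu$.

The first is Katok's entropy formula \cite{K}. Given $\eps,\eta>0$, there is $\delta>0$ such that for all large $n$, every set of measure at least $\eta$ contains an $(n,\delta)$-separated set of cardinality at least $e^{n(h(\nu)-\eps)}$.

The second is Liu's inequality \cite{Liu}. Let $p_\nu(\omega)$ be the conditional probability of $\omega$ given $F\omega$. Then
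\begin{equation}\label{eq:Liu}
h(\nu)\leq-\int\log p_\nu\,d\nu\qquad\text{if }\lambda(\nu)\geq0.
\end{equation}

The third concerns ergodic measures $\nu,\nu'$ whose fiber exponents are nonzero and have the same sign. Write $\nu\preceq\nu'$ if $W^u(\hat z)$ meets $W^s(z')$ transversally for all backward orbits $\hat z$ and points $z'$ in sets of positive measure for $\nu$ and $\nu'$, respectively. If $\lambda>0$, then $W^u(\hat z)$ is open, and it suffices that $z'\in W^u(\hat z)$. If $\lambda<0$, then $W^u(\hat z)$ is the strong unstable curve and local stable manifolds are vertical arcs.

\begin{theorem}\label{thm:LOP}
If $\nu,\nu'$ are ergodic equilibrium states for a H\"older potential and $\nu\preceq\nu'\preceq\nu$, then $\nu=\nu'$.
\end{theorem}

\begin{proof}
By \cite[Section 3]{LOP}, both measures lift to one irreducible countable Markov shift, under a H\"older coding that preserves the entropy of invariant measures. The lifts are equilibrium states for a bounded H\"older potential, so they coincide by \cite{BS}.
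\end{proof}

\subsection{Fiberwise Transfer Operators}
Given $n\geq1$ and an \emph{amplitude} $A\in C^\alpha(\TT^2)$, where $0<\alpha\leq1$, define
\[M_Au(z)=\sum_{F^n\omega=z}A(\omega)J_n(\omega)^{-1/2}u(\omega).\]
Then $M_A^k$ is the operator for $F^{kn}$ with amplitude $A_k=\prod_{i<k}A\circ F^{in}$. For $x\in[0,1)$, the function $M_Au(x,\cdot)$ depends only on the family $u_w=u(x_w,\cdot)$, $|w|=n$. This defines a fiberwise operator $M_x$ from families $(u_w)$ to $L^2(\TT)$, and
\begin{equation}\label{eq:dual}
\langle M_x(u_w),v\rangle=\sum_w\int(AJ_n^{1/2})(x_w,y)\,u_w(y)\,\overline{v(g_n(x_w,y))}\,dy.
\end{equation}

\section{A Bound on the Essential Spectral Radius}\label{sec:qc}

In this section and the next, $\varphi\in C^\alpha$ satisfies \eqref{G} and is normalized by $P(\varphi)=0$.

\begin{theorem}\label{thm:qc}
There is $c>0$ such that the following holds for arbitrarily large $n$. There are a probability measure $Q$ on $\TT$, with $Q(I)\geq C_n^{-1}|I|^2$ for all arcs $I$, and a Banach space $\BB$ with continuous inclusions
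\[C^\alpha(\TT^2)\subset\BB\subset L^2(\mm),\qquad\mm=Q\times\Leb,\]
the first of them dense, such that for all $A\in C^\alpha$ the operator $M_A$ is bounded on $\BB$ and
\[r_{\mathrm{ess}}(M_A)\leq e^{-cn}\sup|Ae^{-S_n\varphi}|.\]
\end{theorem}

\subsection{A Fractal Uncertainty Principle}
Fix $\Lambda\geq10^5$. A \emph{tree of depth $p$} consists of a measure space $(\Omega,\rho)$ of mass at most $1$, a measurable function $s\colon\Omega\to\RR$, and successively finer finite partitions $\cA_0,\dots,\cA_p$ with $\diam s(U)\leq\Lambda^{-i}$ for $U\in\cA_i$.

Suppose an interval of length $6\Lambda^{-i-1/8}$ is assigned to each $U\in\cA_i$, for each $i<p$. We say that $\omega$ \emph{hits} at level $i$ if $s(\omega)$ lies in the interval assigned to its atom in $\cA_i$. The tree is \emph{diffuse} if, for every assignment, the points that hit at $p/8$ or more levels have measure at most $2^{-p}$.

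\begin{proposition}\label{prop:FUP}
There is $c_0=c_0(\Lambda)>0$ such that for any diffuse trees $(\Omega,\rho,s,\cA_i)$ and $(\Omega',\rho',s',\cA_i')$ of depth $p$, the operator $\mathcal K\colon L^2(\rho)\to L^2(\rho')$ with kernel $\exp(\mathrm i\Lambda^{p-1}s(\omega)s'(\omega'))$ has norm at most $4e^{-c_0p}$.
\end{proposition}

\begin{proof}
We ignore null atoms. Call $U\in\cA_i$, $i<p$, \emph{narrow} if the conditional variance of $s$ on $U$ is at most $\Lambda^{-2i-1/4}$. Let $\mathsf n(\omega)$ count the levels at which the atom of $\omega$ is narrow, and define $\mathsf n'$ likewise.

Mark each child of a narrow $U\in\cA_i$ on which $s$ comes within $2\Lambda^{-i-1/8}$ of its mean over $U$. By Chebyshev's inequality the marked children carry at least $3/4$ of $U$. They are mapped by $s$ into an interval of length $6\Lambda^{-i-1/8}$. If $\mathsf n^*(\omega)$ counts the marked atoms containing $\omega$, then successive conditioning gives $\int2^{\mathsf n}3^{-\mathsf n^*}d\rho\leq1$. Since the tree is diffuse,
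\begin{equation}\label{eq:narrow}
\rho(\mathsf n\geq p/4)\leq2^{-p}+(3/4)^{p/8}.
\end{equation}
The same bound holds for $\mathsf n'$.

We now induct on scales, following \cite{DJ}. Fix $f\in L^2(\rho)$. For each atom $U$ choose $s_U\in s(U)$, and let $f_U(t)$ be the average of $e^{\mathrm it(s-s_U)}f$ over $U$. For an atom $V$ of the second tree, let $I_V$ be the closed convex hull of $\Lambda^{p-1}s'(V)$. Put
\[a(U,V)=\sup_{I_V}\max\big(|f_U|,\tfrac14\Lambda^i|f_U'|\big)\qquad(U\in\cA_i,\ V\in\cA'_{p-i}).\]

Take $U\in\cA_i$ and $V\in\cA'_{p-i-1}$, so that $|I_V|\leq\Lambda^i$. Let $U'$ and $V'$ be random children with the conditional distributions, and set $R^2=\EE\,a(U',V)^2$. From $f_U(t)=\EE\,e^{\mathrm it(s_{U'}-s_U)}f_{U'}(t)$ we get $|f_U|\leq R$ and $\frac14\Lambda^i|f_U'|\leq R/2$ on $I_V$. If $t_{V'}$ maximizes $|f_U|$ on $I_{V'}$, it follows that
\begin{equation}\label{eq:step}
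a(U,V')^2\leq\tfrac14R^2+\tfrac34|f_U(t_{V'})|^2\leq R^2.
\end{equation}
Each $f_{U'}$ varies by at most $4a(U',V)/\Lambda$ on $I_V$. Therefore
\[(\EE|f_U(t_{V'})|^2)^{1/2}\leq(\|E\|+4/\Lambda)R,\]
where $E$ is the kernel $\exp(\mathrm it_{V'}s_{U'})$ acting between the $L^2$ spaces of the two distributions.

Suppose neither $U$ nor $V$ is narrow. Then $s_{U'}$ and $t_{V'}$ have standard deviations at least $\frac12\Lambda^{-i-1/8}$ and $\frac12\Lambda^{i-1/8}$. Independent copies satisfy $|(s_1-s_2)(t_1-t_2)|\leq1$, so
\begin{align*}
\|E\|^4\leq\operatorname{tr}(E^*E)^2&=\EE\cos\big((s_1-s_2)(t_1-t_2)\big)\\
&\leq1-\tfrac43\Var(s_{U'})\Var(t_{V'})\leq1-\tfrac1{12}\Lambda^{-1/2}.
\end{align*}
Thus $\|E\|+4/\Lambda\leq1-\Lambda^{-1/2}/48+4/\Lambda<1$. Together with \eqref{eq:step}, this gives $\eta=\eta(\Lambda)>0$ such that in all cases
\[\EE\,a(U,V')^2\leq\exp\big(-\eta(1-\mathbf 1_{U\text{ narrow}}-\mathbf 1_{V\text{ narrow}})\big)\,\EE\,a(U',V)^2.\]

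Let $\mathsf n(U)$ and $\mathsf n'(V)$ count narrow strict ancestors. The last inequality says that the sums
\[G_i=\sum_{U\in\cA_i}\sum_{V\in\cA'_{p-i}}\rho(U)\rho'(V)e^{\eta(\mathsf n(U)-\mathsf n'(V))}a(U,V)^2\]
satisfy $G_i\leq e^{-\eta}G_{i+1}$. Applying Cauchy--Schwarz at both ends, we obtain
\[\int e^{-\eta\mathsf n'}|\mathcal Kf|^2d\rho'\leq G_0\leq e^{-\eta p}G_p\leq e^{-\eta p}\int e^{\eta\mathsf n}|f|^2d\rho.\]
So the part of $\mathcal K$ on $\{\mathsf n<p/4\}\times\{\mathsf n'<p/4\}$ has norm at most $e^{-\eta p/4}$. By \eqref{eq:narrow}, the remainder has Hilbert--Schmidt norm at most $2(3/4)^{p/16}$.
\end{proof}

\subsection{Two Diffuse Trees}
Choose $0<\gamma<\log N$ with $\Pt(\varphi)<-\gamma$. Choose integers $K,L$ with $\kappa_+^K\leq N^{-6}$ and $N^{L/8}\geq12\kappa_-^{-2}$, and put $\eps_0=\gamma/(32KL)$. By \eqref{eq:ZW} we can fix $\ell$ so large that
\[Z_\ell,W_\ell\leq e^{\eps_0\ell},\quad 2\Theta_\ell^{2B}\leq e^{-\gamma\ell},\quad 2N^{-\ell}\leq e^{-\gamma\ell},\quad e^{\gamma\ell/16}\geq8,\quad\Lambda:=N^{L\ell}\geq10^5.\]
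The remaining parameter is a large integer $p$. Set $m=pL\ell$ and $n=Km$, so that $\Lambda^p=N^m$.

Let $W=2\max(1,W_m)$. Let $Q$ be the law of a point of $[0,1)$ whose successive blocks of $m$ digits are independent, with
\[Q([w])=q(w)/W+c_*N^{-m}\qquad(|w|=m),\]
where $c_*\in[\frac12,1]$ makes the total mass $1$. Since $Q([w])\geq N^{-2m}$, this measure has the lower bound required in Theorem \ref{thm:qc}. Put $Z=\max(Z_n,W^K)$. Then $1\leq Z\leq e^{o(n)}$ as $p\to\infty$, and
\begin{equation}\label{eq:qQ}
q(w)\leq Z\,Q([w])\qquad(|w|=n).
\end{equation}
Let $\rho_z$ be the measure on $F^{-n}z$ with weights $e^{S_n\varphi}/Z$.

\begin{lemma}\label{lem:trees}
There is $c_1>0$ such that for all large $p$, all $z$, and all real $\vartheta$ with $N^m\leq|\vartheta|\leq8\pi N^{2m}$, the kernel $e^{\mathrm i\vartheta ts_n(\omega)}$ defines an operator $L^2(Q)\to L^2(\rho_z)$ of norm at most $4N^{-c_1m}$.
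\end{lemma}

\begin{proof}
By Proposition \ref{prop:FUP} it suffices to construct two diffuse trees. We use the following count. Suppose paths are built in steps, and the steps available at any stage have total weight at most $1$. Suppose that at each of $p$ strictly increasing stopping times, a set of steps of weight at most $e^{-\gamma\ell}$ is singled out. Then the paths that take such a step at least $p/8$ times have total weight at most $2^pe^{-\gamma\ell p/8}$. Our choices give
\begin{equation}\label{eq:count}
e^{\eps_0n}\,2^pe^{-\gamma\ell p/8}\leq4^{-p}.
\end{equation}

The first tree is $([0,1),Q)$, with $s'(t)=t$ and the cylinders of generation $iL\ell$ at level $i$. A hit at level $i$ leaves at most two choices for the next $\ell$ digits. The law of the first $m$ digits is bounded by the sum of two products over blocks $w'$ of length $\ell$, namely $e^{\eps_0m}\prod e^{-\eps_0\ell}q(w')$ and $\prod N^{-\ell}$. Since $q(w')\leq\Theta_\ell^{2B}$, the count applies to both. By \eqref{eq:count} this tree is diffuse.

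The second tree is $(F^{-n}z,\rho_z)$, with $s=\vartheta\Lambda^{1-p}s_n$. Put $d_i=\Lambda^{p-1-i}/|\vartheta|<1$. Let $k_i(\omega)$ be the least multiple $k$ of $\ell$ with $2Br_k(F^{n-k}\omega)\leq d_i$. Since $\kappa_+^n\leq N^{-6m}$, we have $k_p\leq n-\ell$ for large $p$. Minimality gives
\[2Br_{k_i}(F^{n-k_i}\omega)>\kappa_-^\ell d_i\geq d_{i+1},\]
so the $k_i$ strictly increase. Let $\cA_i$ group the points $\omega$ by the values of $k_i$ and $F^{n-k_i}\omega$. By \eqref{eq:slope} this is a tree.

Fix an atom of $\cA_i$ and write $k=k_i$. By \eqref{eq:slope}, a hit confines $s_{n-k}(\omega)$ to an interval of length at most $12B\Lambda^{-1/8}\kappa_-^{-\ell}\leq B\kappa_-^\ell$, determined by the atom. If $\sigma$ is its midpoint, then \eqref{eq:slope} gives
\[F^{n-k-\ell}\omega\in\cT_\ell^{2B}(F^{n-k}\omega,\sigma).\]
Apply the count to backward steps of length $\ell$ with weights $e^{S_\ell\varphi-\eps_0\ell}$. By \eqref{eq:count} this tree is diffuse as well.
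\end{proof}

\subsection{Estimates for the Fiberwise Operators}
From now on $|A|\leq e^{S_n\varphi}$. Constants $C$ are independent of $n$ and $A$, while $C_n$ may depend on both. Give families the norm $\|(u_w)\|^2=\sum_wQ([w])\|u_w\|_{L^2}^2$. Cauchy--Schwarz over the preimages, a change of variables and \eqref{eq:qQ} give
\begin{equation}\label{eq:basic}
\|M_x(u_w)\|^2\leq Z_n\sum_wq(w)\|u_w\|^2\leq Z^2\|(u_w)\|^2.
\end{equation}
Since $m$ divides $n$, we have $\int\|(u(x_w,\cdot))_w\|^2dQ(x)=\|u\|_{L^2(\mm)}^2$. So $M_A$ has norm at most $Z$ on $L^2(\mm)$.

Let $j_0$ be a large integer. For $j>j_0$, let $\Pi_j$ project onto the frequencies $2^j\leq|\xi|<2^{j+1}$ in $y$. Let $\Pi_{j_0}$ project onto $|\xi|<2^{j_0+1}$. Let $k(j)$ be the least multiple of $m$ with $N^{k(j)}\geq2^j$. Call the pair $(j,j')$ \emph{close} if
\[n\log_2(N\kappa_-)-2\leq j'-j\leq n\log_2(N\kappa_+)+2.\]

\begin{lemma}\label{lem:three}
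If $j_0$ is large enough in terms of $n$ and $A$, then the following hold for $j,j'\geq j_0$, with constants independent of $j_0$.
\begin{enumerate}
\item If $(j,j')$ is not close, then $\|\Pi_jM_x\Pi_{j'}\|\leq C_n2^{-\alpha\max(j,j')/2}$.
\item If $|x-x'|\leq2^{-j}$, then $\|\Pi_j(M_x-M_{x'})\|\leq CZ(2^j|x-x'|)^\alpha$.
\item If $j>j_0$ and $I$ is a cylinder of generation $k(j)-2m$, then for every family $(u_w)$,
\[\frac1{Q(I)}\int_I\|\Pi_jM_x(u_w)\|^2dQ(x)\leq(5ZN^{-c_1m})^2\|(u_w)\|^2.\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $R=2^{\max(j,j')}$. Mollifying $A$ in $y$ at scale $R^{-1/2}$ changes $M_x$ by at most $C_nR^{-\alpha/2}$. By \eqref{eq:dual}, the matrix entries in the Fourier basis are oscillatory integrals with phase $\xi'y-\xi g_n(x_w,y)$. The derivative of the phase has modulus at least $R/C_n$. Four integrations by parts bound each of the $O(R^2)$ entries by $C_nR^{-2}$. So the mollified operator has Hilbert--Schmidt norm at most $C_n/R$.

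(2) Take $(u_w)$ and $v=\Pi_jv$ of norm $1$ in \eqref{eq:dual}. Changing $x$ in the factor $AJ_n^{1/2}$ costs at most $C_n|x-x'|^\alpha\leq(2^j|x-x'|)^\alpha$. For the other factor, use
\[\frac{d}{dx}v(g_n(x_w,y))=s_n(x_w,y)\,v'(g_n(x_w,y)).\]
Between $x_w$ and $x'_w$ the function $e^{S_n\varphi}J_n^{1/2}$ varies by at most a factor $2$. Thus \eqref{eq:basic} bounds this contribution by $2BZ|x-x'|\,\|v'\|\leq CZ2^j|x-x'|$.

(3) Write $k=k(j)-2m$, so that $N^m<2^jN^{-k}\leq N^{2m}$. Parametrize $I$ by $x(t)=x_0+N^{-k}t$. The conditional law of $t$ is $Q$. By duality we must bound $X=\|\int M_{x(t)}^*v_t\,dQ(t)\|$, where $v_t=\Pi_jv_t$ and $\int\|v_t\|^2dQ=1$. The $w$-component of $M_x^*v$ is
\[Q([w])^{-1}(\bar AJ_n^{1/2})(x_w,\cdot)\,v(g_n(x_w,\cdot)).\]

Let $v^*(y)$ be the maximum of $|v|+2^{-j}|v'|$ within distance $C_n2^{-j}$ of $y$. The Sobolev and Bernstein inequalities give $\|v_t^*\|\leq C_n\|v_t\|$. In the expressions below, changing a coefficient by $\epsilon$, or the argument of $v_t$ by $\epsilon2^{-j}$, produces a pointwise error at most $C_n\epsilon v_t^*$.

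First freeze $\bar AJ_n^{1/2}$ at $x_0$ and linearize $g_n$ in $t$. Then use \eqref{eq:qQ} and change variables. Up to an error tending to $0$ as $j\to\infty$, we find that $X^2$ is at most
\[Z^2\int\!\!\int\Big|\int v_t\big(y+N^{-k}ts_n(\omega)\big)\,dQ(t)\Big|^2d\rho_{(x_0,y)}(\omega)\,dy.\]
Fix a trigonometric polynomial $\zeta$ with $\int|\zeta|^2=1$, and insert the factor $1=\int|\zeta(y-y_1)|^2dy_1$. Replace the weights and slopes of the preimages of $(x_0,y)$ by those of the preimages of $(x_0,y_1)$. This costs at most $C_n(\int|\zeta(y)|^2|y|^{2\alpha}dy)^{1/2}$, which is as small as we wish if $\zeta$ is concentrated near $0$. With $\zeta$ fixed, we may shift its argument by $N^{-k}ts_n(\omega)$ at a cost tending to $0$ as $j\to\infty$. Writing $V_t=\zeta(\cdot-y_1)v_t$, we are left with
\[Z^2\int\!\!\int\!\!\int\Big|\int V_t\big(y+N^{-k}ts_n(\omega)\big)\,dQ(t)\Big|^2dy\,d\rho_{(x_0,y_1)}(\omega)\,dy_1.\]
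The frequencies of $V_t$ satisfy $2^{j-1}\leq|\xi|\leq2^{j+2}$. Apply Parseval's identity in $y$, and then Lemma \ref{lem:trees} with $\vartheta=2\pi\xi N^{-k}$. The last expression is at most
\[(4ZN^{-c_1m})^2\iint\|V_t\|^2\,dQ(t)\,dy_1=(4ZN^{-c_1m})^2.\]
All errors are uniform in $I$ and $(v_t)$, so (3) follows.
\end{proof}

\subsection{The Banach Space}

\begin{proof}[Proof of Theorem \ref{thm:qc}]
By scaling we may assume $|A|\leq e^{S_n\varphi}$. Let $E_k$ be the conditional expectation in $x$, with respect to $Q$, on the cylinders of generation $k$. Below, $k$ and $k'$ are multiples of $m$. Define
\[D_{j,k(j)}=\Pi_jE_{k(j)},\qquad D_{j,k}=\Pi_j(E_k-E_{k-m})\quad(k>k(j)).\]
These are orthogonal projections of finite rank on $L^2(\mm)$, and they sum to the identity. Put $\beta=\min(\alpha/8,c_1/4)$, and let $\BB'$ be the space on which
\[\|u\|_{\BB}=\sum_{j\geq j_0}\sum_{k\geq k(j)}N^{\beta(k-k(j))}\|D_{j,k}u\|_{L^2(\mm)}\]
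is finite. Different choices of $j_0$ give equivalent norms, so $\BB'$ does not depend on $A$. Since
\[\|D_{j,k}u\|\leq C_{n,j_0}\min(2^{-\alpha j},N^{-\alpha k})\|u\|_{C^\alpha},\]
the space $C^\alpha$ embeds in $\BB'$. Let $\BB$ be its closure. As $M_A$ preserves $C^\alpha$, it suffices to prove the bounds on $\BB'$.

The norm is an $\ell^1$ sum, so we may treat one block at a time. Let $u=D_{j',k'}u$ have $L^2$ norm $1$, and put $a_j=\|\Pi_jM_Au\|_{L^2}/Z\leq1$. If $k\geq k^*:=\max(k(j),k'-n)$, then the family $(u(x_w,\cdot))_w$ is constant as $x$ ranges over a cylinder of generation $k$. So Lemma \ref{lem:three}(2) gives
\[\|D_{j,k+m}M_Au\|\leq Z\min\big(a_j,CN^{-\alpha(k-k(j))}\big)\leq CZa_j^{1/2}N^{-\alpha(k-k(j))/2}.\]
For $k\leq k^*$ we use $\|D_{j,k}M_Au\|\leq Za_j$. Summing the two geometric series yields
\begin{equation}\label{eq:column}
\frac{\|\Pi_jM_Au\|_\BB}{\|u\|_\BB}\leq CZN^{\beta m}a_j^{1/2}\,N^{\beta(k'-n-k(j))^+-\beta(k'-k(j'))}.
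\end{equation}

If $(j,j')$ is not close, then Lemma \ref{lem:three}(1) bounds \eqref{eq:column} by
\[C_n2^{-\alpha\max(j,j')/4+\beta j'}\leq C_n2^{-\alpha j/8}.\]
The sum of these terms over $j\geq j_0$ is at most $N^{-\beta m}$ when $j_0$ is large.

There are at most $Cn$ values of $j$ for which $(j,j')$ is close. For them $2^{j'}\leq4(N\kappa_+)^n2^j$, and so $k(j')\leq k(j)+n-4m$. There are three cases.
\begin{itemize}
\item If $k'-n\geq k(j)-m$, then $(k'-n-k(j))^+\leq k'-k(j')-3m$. Hence \eqref{eq:column} is at most $CZN^{-2\beta m}$.
\item If $k'-n\leq k(j)-2m$ and $j>j_0$, then $a_j\leq5N^{-c_1m}$ by Lemma \ref{lem:three}(3). Hence \eqref{eq:column} is at most $CZN^{-\beta m}$.
\item The case $k'-n\leq k(j)-2m$ and $j=j_0$ occurs for only finitely many $(j',k')$.
\end{itemize}
Thus $M_A$ is bounded, and it differs from an operator of finite rank by at most $CnZN^{-\beta m}$. Since $Z\leq e^{o(n)}$, the theorem holds for all large $p$ with $c=\beta\log N/(2K)$.
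\end{proof}

We record an interpolation inequality. If $v\in C^\alpha$, then $|v|\geq\|v\|_\infty/2$ on a ball of radius comparable to $(\|v\|_\infty/\|v\|_{C^\alpha})^{1/\alpha}$. A ball of radius $r$ has $\mm$-measure at least $r^3/C_n$. Therefore
\begin{equation}\label{eq:interp}
\|v\|_\infty^{2\alpha+3}\leq C_n\|v\|_{L^2(\mm)}^{2\alpha}\|v\|_{C^\alpha}^3.
\end{equation}

\section{Finiteness of Equilibrium States}\label{sec:finite}

In this section constants $C$ may depend on $n$, but not on the number $k$ of iterates.

\subsection{The Spectral Radius}
For an amplitude $A>0$, put $\varrho(A)=\limsup_k(\int M_A^k1\,d\mm)^{1/k}$. It is at most the spectral radius $r(M_A)$ on $\BB$.

\begin{lemma}\label{lem:radius}
\begin{enumerate}
\item If $r(M_A)>r_{\mathrm{ess}}(M_A)$, then $r(M_A)=\varrho(A)$, and this number is an eigenvalue.
\item For any $n$, any amplitude $A>0$ for $F^n$, and any ergodic $\nu$,
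\[\log\varrho(A)\geq nh(\nu)+\int\log A\,d\nu-n|\lambda(\nu)|/2.\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $r=r(M_A)$. By density, some $u\in C^\alpha$ has a nonzero component in the finite-dimensional spectral subspace of the eigenvalues of modulus $r$. Then $\|M_A^ku\|_{L^1}^{1/k}\to r$. Since $|M_A^ku|\leq\|u\|_\infty M_A^k1$, we get $\varrho(A)=r$. By Pringsheim's theorem, $\sum_kt^k\int M_A^k1\,d\mm$ is singular at $t=1/r$. So $r$ is in the spectrum.

(2) Fix $\eps>0$ and write $\lambda=\lambda(\nu)$. On a set of positive measure we have, for all $i$ and $k$,
\[|\log J_i-i\lambda|\leq C+\eps i,\qquad\log A_k\geq k\Big(\int\log A\,d\nu-\eps\Big)-C.\]
For large $k$ this set contains $e^{kn(h(\nu)-\eps)}$ points that are $(kn,\delta)$-separated. Fix $x\in[0,1)$. For each of these points $z=(x',y')$, let $[w]$ be the cylinder of generation $kn$ containing $x'$. Let $I_z$ be the vertical arc of length $e^{-kn(\lambda^++2\eps)}$ centered at $(x_w,y')$.

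By the cone condition and induction on $i\leq kn$, the arc $F^iI_z$ stays within $CN^{i-kn}+Ce^{-\eps kn}$ of $F^iz$. So $A_k$ and $J_{kn}$ on $I_z$ are comparable to their values at $z$. Points $z$ whose arcs meet are $\delta$-close until time $kn-O(1)$, so the arcs have bounded overlap. Taking $u=v=1$ in \eqref{eq:dual} gives
\[\log\int M_A^k1(x,y)\,dy\geq k\Big(nh(\nu)+\int\log A\,d\nu+\frac{n\lambda}2-n\lambda^+-C\eps\Big)-O(1),\]
with the coefficient of $\eps$ depending only on $n$. Integrate in $x$ and let $\eps\to0$.
\end{proof}

For $|\theta|\leq1/2$ we have $J^{1/2+\theta}\leq1+J$. So for $A=e^{S_n\varphi}J_n^\theta$, formula \eqref{eq:dual} gives $\int M_A^k1\,d\mm\leq W_{kn}+Z_{kn}$. By \eqref{eq:ZW},
\begin{equation}\label{eq:upper}
\varrho(e^{S_n\varphi}J_n^\theta)\leq1\qquad(|\theta|\leq1/2).
\end{equation}
We use this to show that an equilibrium state cannot have a small exponent by alternating long periods of expansion and contraction.

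\begin{lemma}\label{lem:flat}
For every $\eps>0$ there are $\delta>0$ and $n_1\geq1$ such that $\int|\log J_{n_1}|\,d\nu\leq\eps n_1$ for every ergodic equilibrium state $\nu$ with $|\lambda(\nu)|\leq\delta$.
\end{lemma}

\begin{proof}
Fix $n$ as in Theorem \ref{thm:qc}, and $0<\theta\leq1/2$ with $\theta|\log J_n|\leq cn/2$. The operators $M_\pm$ with amplitudes $e^{S_n\varphi}J_n^{\pm\theta}$ have essential spectral radius less than $1$. By Lemma \ref{lem:radius}(1) and \eqref{eq:upper}, they have spectral radius at most $1$. Hence $\|M_+^k+M_-^k\|\leq e^{o(k)}$.

This sum is an operator for $F^{kn}$ whose amplitude is at least $\exp(S_{kn}\varphi+\theta|\log J_{kn}|)$. By Lemma \ref{lem:radius}(2), every ergodic equilibrium state satisfies
\[\theta\int|\log J_{kn}|\,d\nu\leq kn|\lambda(\nu)|/2+o(k),\]
uniformly in $\nu$. Take $\delta=\theta\eps$ and $n_1=kn$ with $k$ large.
\end{proof}

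\subsection{Zero Exponent}

\begin{proposition}\label{prop:zero}
There are finitely many ergodic equilibrium states with $\lambda=0$.
\end{proposition}

\begin{proof}
Suppose there is one, and fix $n$ as in Theorem \ref{thm:qc}. By Lemma \ref{lem:radius} and \eqref{eq:upper}, the operator with amplitude $e^{S_n\varphi}$ has spectral radius $1$, and $1$ is an eigenvalue of finite algebraic multiplicity $d$. We show that there cannot be $d+1$ distinct such states $\nu_0,\dots,\nu_d$.

These measures would be mutually singular. So for each $\eta>0$ there is a smooth partition of unity $\psi_0,\dots,\psi_d$ with $\int\psi_i\,d\nu_i\geq1-\eta$. For $a\in\mathbb C^{d+1}$, let $M(a)$ have amplitude $\exp S_n(\varphi+\sum a_i\psi_i)$. By the closed graph theorem $A\mapsto M_A$ is a bounded linear map, so $M(a)$ is holomorphic in $a$. For small real $a$, Lemma \ref{lem:radius} shows that $r(M(a))=e^{nb(a)}$ is an eigenvalue, where
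\[\max_ia_i-2\eta\|a\|_\infty\leq b(a)\leq\max_ia_i.\]

Let $\Delta(a,b)$ be the determinant of $e^{nb}-M(a)$ on the spectral subspace of the eigenvalues near $1$. It is holomorphic near the origin, and $\Delta(0,b)=(e^{nb}-1)^d$. Its lowest nonzero homogeneous part $\Delta_\eta$ therefore has degree at most $d$. Let $t\downarrow0$ in $\Delta(ta,b(ta))=0$. We find that for each real $a$, the polynomial $\Delta_\eta(a,\cdot)$ vanishes at a point within $2\eta\|a\|_\infty$ of $\max_ia_i$.

Normalize the coefficients of $\Delta_\eta$ and let $\eta\to0$ along a subsequence. The limit is a nonzero polynomial of degree at most $d$ that vanishes on the graph $b=\max_ia_i$. This graph contains an open piece of each of the $d+1$ hyperplanes $b=a_i$. So the polynomial is divisible by $\prod_i(b-a_i)$, a contradiction.
\end{proof}

\subsection{Nonzero Exponent}

\begin{proposition}\label{prop:nonzero}
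There are finitely many ergodic equilibrium states with $\lambda\neq0$.
\end{proposition}

\begin{proof}
Put $\eps=\alpha c/100$, and let $\delta$ and $n_1$ be given by Lemma \ref{lem:flat}.

\emph{Step 1: exponents away from zero.} This case is standard. If $\lambda(\nu)>\delta$, the maximal ergodic theorem gives a set of backward orbits $(z_{-i})$ of positive measure with $J_i(z_{-i})\geq e^{\delta i/2}$ for all $i$. By \eqref{eq:inverse} and uniform continuity of $\log J_1$, their unstable manifolds contain the ball about $z_0$ of a radius $r$ depending only on $\delta$. If $\lambda(\nu)<-\delta$, then likewise a set of points of positive measure has stable arcs of radius $r$. Two measures of the same sign whose good sets have support points within $r/(10B)$ satisfy $\nu\preceq\nu'\preceq\nu$. By compactness and Theorem \ref{thm:LOP}, only finitely many ergodic equilibrium states have $|\lambda|>\delta$.

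\emph{Step 2: a penalized operator.} Let
\[\tilde\varphi=\varphi-\frac2{n_1}|\log J_{n_1}|-\eps.\]
For the remaining equilibrium states, Lemma \ref{lem:flat} gives
\begin{equation}\label{eq:free}
h(\nu)+\int\tilde\varphi\,d\nu-\tfrac12|\lambda(\nu)|\geq-\tfrac72\eps.
\end{equation}
We have $n_1\log J_n=S_n\log J_{n_1}+O(n_1^2)$. So for large $n$ the amplitude $A=e^{S_n\tilde\varphi}$ satisfies
\begin{equation}\label{eq:pen}
A\leq e^{S_n\varphi-2|\log J_n|}.
\end{equation}
Write $M=M_A$. By \eqref{eq:inverse} and \eqref{eq:pen}, the H\"older seminorm obeys
\[|Mu|_\alpha\leq2(B+2)Z_n|u|_\alpha+C\|u\|_\infty,\qquad\|Mu\|_\infty\leq Z_n\|u\|_\infty.\]
In the same way, the operators $v\mapsto(AJ_n^{1/2})(x_w,\cdot)\,v(g_n(x_w,\cdot))$ have norm at most $4q(w)$ on $C^\alpha(\TT)$, for the norm $\|v\|_\infty+\eta_0|v|_\alpha$ with $\eta_0$ small. Fix $n$ as in Theorem \ref{thm:qc}, so large that \eqref{eq:pen} holds and both $2(B+2)Z_n$ and $4W_n$ are less than $e^{\eps n}$. Then for all $u\in C^\alpha(\TT^2)$ and $x\in[0,1)$,
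\begin{equation}\label{eq:holder}
\|M^ku\|_{C^\alpha}+\sum_{|w|=kn}\big\|(A_kJ_{kn}^{1/2}\,u\circ F^{kn})(x_w,\cdot)\big\|_{C^\alpha(\TT)}\leq Ce^{\eps nk}\|u\|_{C^\alpha}.
\end{equation}
Let $R$ be the spectral projection of $M$ for the eigenvalues of modulus at least $e^{-cn/2}$. It has finite rank $d$, and
\begin{equation}\label{eq:decay}
\|M^k(1-R)\|_{\BB}\leq Ce^{-cnk/2}.
\end{equation}

Suppose infinitely many ergodic equilibrium states have $0<|\lambda|\leq\delta$ and exponents of one sign. By Theorem \ref{thm:LOP}, for any two of them the relation $\preceq$ fails in at least one direction. By Ramsey's theorem we can find $\nu_0,\dots,\nu_d$ among them with
\begin{equation}\label{eq:order}
\nu_i\not\preceq\nu_j\quad\text{whenever }i<j.
\end{equation}

\emph{Step 3: positive exponents.} Choose open discs $D_i$ with $\nu_i(D_i)>0$, such that $D_i\subset W^u(\hat z)$ for a set of $\hat z$ of positive measure for $\nu_i$. Put $U_i=\bigcup_{k\geq0}F^kD_i$. By \eqref{eq:order}, $\nu_j(U_i)=0$ for $i<j$. Choose smooth $u_i\geq0$ supported in $D_i$ with $\int u_i\,d\nu_i>0$.

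Some nontrivial combination $u=\sum b_iu_i$ satisfies $Ru=0$. By \eqref{eq:decay}, \eqref{eq:holder} and \eqref{eq:interp},
\[\|M^ku\|_\infty\leq Ce^{(\eps-\alpha c/5)nk}=Ce^{-19\eps nk}.\]
Let $j$ be the largest index with $b_j\neq0$. Since $M^ku_i$ vanishes outside $U_i$, we have $M^ku=b_jM^ku_j$ almost everywhere for $\nu_j$. On the other hand, the definition of $p_{\nu_j}$ gives
\[\int M^ku_j\,d\nu_j\geq\int u_j\exp S_{kn}\big(\tilde\varphi-\tfrac12\log J_1-\log p_{\nu_j}\big)\,d\nu_j.\]
By \eqref{eq:Liu}, \eqref{eq:free} and the ergodic theorem, the right side exceeds $e^{-5\eps nk}$ for large $k$. This is a contradiction.

\emph{Step 4: negative exponents.} We use the dual argument. For each $i$ choose a set $G_i$ of positive $\nu_i$-measure with two properties. Its points have stable arcs of uniform size that contract at a uniform exponential rate, and the Birkhoff averages of $\tilde\varphi+\frac12\log J_1$ converge uniformly on it. Choose a backward orbit in the support of the lift of $\nu_i$, restricted to the orbits ending in $G_i$. Let $y=\gamma_i(x)$ be a local piece of its unstable curve. After shrinking $G_i$, we may assume that this piece crosses the stable arc of every point of $G_i$. We may also choose a smooth function $0\leq\chi_i\leq1$, supported in the domain of $\gamma_i$ and equal to $1$ near the closure of the projection of $G_i$.

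Let $K_i$ be the closure of the forward orbit of the graph of $\gamma_i$. If $\nu_j(K_i)>0$, then some iterate of the unstable curve crosses the stable arcs of a set of positive $\nu_j$-measure. By continuity the same holds for all nearby backward orbits, so $\nu_i\preceq\nu_j$. Hence $\nu_j(K_i)=0$ for $i<j$. Let $v_0=1$, and let $v_j$ be the distance to $K_0\cup\dots\cup K_{j-1}$. Then $v_j>0$ almost everywhere for $\nu_j$.

Some nontrivial combination $v=\sum b_jv_j$ satisfies $\int(Ru)v\,d\mm=0$ for all $u\in\BB$. Let $i$ be the smallest index with $b_i\neq0$, and normalize $b_i=1$. Then $v=v_i$ on $K_i$. Define
\[\Psi_k(t)=\int\sum_{|w|=kn}\chi_i(x_w)\,\big(A_kJ_{kn}^{1/2}\,v\circ F^{kn}\big)\big(x_w,\gamma_i(x_w)+t\big)\,dQ(x).\]
Let $\zeta_\eta$ be a smooth approximate identity of width $\eta$, and put $u_\eta(x,y)=\chi_i(x)\zeta_\eta(y-\gamma_i(x))$. Then $\|u_\eta\|_{C^\alpha}\leq C\eta^{-2}$, and \eqref{eq:dual} gives $\int\Psi_k\zeta_\eta\,dt=\int(M^ku_\eta)v\,d\mm$. By \eqref{eq:decay} and \eqref{eq:holder},
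\[|\Psi_k(0)|\leq C\eta^{-2}e^{-cnk/2}+C\eta^\alpha e^{\eps nk}.\]
Taking $\eta=e^{-cnk/8}$ yields $|\Psi_k(0)|\leq Ce^{-11\eps nk}$.

All terms of $\Psi_k(0)$ are nonnegative, and we now bound their sum from below. For a small $\eta_1>0$ independent of $k$, the set of $z\in G_i$ with $v_i(F^{kn}z)>\eta_1$ has measure at least $\nu_i(G_i)/2$. Take such a $z$, and write its base point as $x'_w$ with $|w|=kn$. For $x\in[0,1)$ and $l\leq kn$, the $l$-th iterates of $z$ and $(x_w,\gamma_i(x_w))$ are within
\[Ce^{-c'l}+C|x-x'|N^{l-kn}\]
of each other, for some $c'>0$. This has two consequences. First, a $(kn,\delta')$-separated set of such points has boundedly many points for each $w$. By Katok's formula at least $e^{kn(h(\nu_i)-\eps/2)}$ words therefore occur. Second, for $x$ in an arc of fixed length, the term of $w$ is at least $C^{-1}(A_kJ_{kn}^{1/2})(z)$. Such arcs have $Q$-measure bounded below. By \eqref{eq:free}, $\Psi_k(0)\geq e^{-5\eps nk}$ for large $k$, a contradiction.
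\end{proof}

Propositions \ref{prop:zero} and \ref{prop:nonzero} prove Theorem \ref{thm:A}.

\section{Genericity of the Pressure Gap}\label{sec:generic}

The following perturbation argument is a weighted, nonlinear version of those in \cite{T08,NTW}.

\begin{proposition}\label{prop:perturb}
Let $F\in\cS$, let $\varphi$ be Lipschitz, and put
\[P_*=\max\{P_0(\varphi),\,P(\varphi)+\log\kappa_+\}.\]
For every $\eps>0$, there are $F'\in\cS$ arbitrarily close to $F$ with $\Pt(F',\varphi)\leq P_*+\eps$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take a countable set of Lipschitz potentials that is dense in $C^0$. By Lemma \ref{lem:tan}, the common continuity points of the corresponding functions $\Pt(\cdot,\varphi)$ form a residual set. At such a point, Proposition \ref{prop:perturb} gives $\Pt(\varphi)\leq P_*$ for these potentials. By continuity the same holds for all $\varphi\in C^0$. If $\varphi$ is hyperbolic, then $P_*<P(\varphi)$.
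\end{proof}

We use finite families $g_t=g+\sum_at_a\psi_a$, with $t$ uniformly distributed in a small cube about $0$. Write $F_t$ for the corresponding map. For fixed $z$, each $\omega\in F^{-n}z$ has a continuation $\omega(t)\in F_t^{-n}z$. Let $s(\omega,t)$ be the value of $s_n$ for $F_t$ at $\omega(t)$.

\begin{lemma}\label{lem:indep}
Let $p\geq1$ and let $\ell$ be large. There is a family such that, on every sufficiently small cube, the following holds. For every $z$, any $\ell+p(2\ell+1)$ points of $F^{-\ell}z$ include points $z_1,\dots,z_p$ for which
\[\operatorname{Prob}\big(s(\omega_i,t)\in I\text{ for all }i\big)\leq C|I|^p\]
for all $n$, all $\omega_i\in F^{-n}z_i\subset F^{-n-\ell}z$, and all intervals $I$. The constant depends only on $p$, $\ell$, the family and the cube.
\end{lemma}

\begin{proof}
Distinct points of $F^{-\ell}z$ are more than $\delta_\ell$ apart, for some $\delta_\ell>0$ independent of $z$. Choose $\delta\ll\delta_\ell$. Draw an arrow $z'\to z''$ between such points if $d(F^kz',z'')<\delta$ for some $1\leq k\leq\ell$.

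Suppose $z'\to z'$. Iterating up to a multiple of $k$ in $[\ell,2\ell)$ shows, for $\delta$ small, that $z'$ is within $\delta_\ell/2$ of one of $z,\dots,F^{\ell-1}z$. So at most $\ell$ points carry loops. Every point has at most $\ell$ outgoing arrows, so the graph on the other points is $(2\ell+1)$-colorable. We can thus select $z_1,\dots,z_p$ with no arrows among them.

Let $\chi$ be a bump function equal to $1$ on $[-2,2]$. Cover $\TT^2$ by finitely many rectangles $|x-x_a|\leq\eta^2$, $|y-y_a|\leq\eta$, where $\eta\ll\delta$, and put
\[\psi_a=(x-x_a)\,\chi\big((x-x_a)/\eta^2\big)\,\chi\big((y-y_a)/\eta\big).\]
Then $|\psi_a|+|\partial_y\psi_a|=O(\eta)$ and $|\partial_x\psi_a|\leq C_0$, with $C_0$ absolute. Also $\partial_x\psi_a=1$ near the $a$-th rectangle. Let $a_i$ index a rectangle containing $z_i$.

Along a backward orbit $(z_{-k})$ of $z$ under $F_t$, put $D_k=\prod_{i=1}^k\partial_yg_t(z_{-i})$. The derivative in $t_a$ of the fiber coordinate of $z_{-k}$ is
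\[\dot y_{-k}=-\sum_{i=1}^k\psi_a(z_{-i})D_{i-1}/D_k.\]
The slopes obey $\sigma_{k-1}=N^{-1}(\partial_xg_t+\sigma_k\partial_yg_t)(z_{-k})$ and $|\sigma_k|\leq B$. Differentiating this recursion gives
\begin{align*}
\partial_{t_a}s&=\sum_kN^{-k}D_{k-1}\big(\partial_x\psi_a(z_{-k})+O(\eta)+O(|\dot y_{-k}|)\big)\\
&=\sum_kN^{-k}D_{k-1}\,\partial_x\psi_a(z_{-k})+O(\eta),
\end{align*}
because $N^{-k}|D_{k-1}\dot y_{-k}|=O(\eta k\kappa_+^k)$.

Apply this to $\omega_j$ with $a=a_i$. Since there are no arrows, the only nonzero term with $k\leq2\ell$ has $k=\ell$ and $i=j$. Divide the $j$-th row of the matrix $(\partial_{t_{a_i}}s(\omega_j,t))$ by the value of $N^{-\ell}D_{\ell-1}$ at $t=0$. The $\psi_{a_i}$ have disjoint supports, so the terms with $k>2\ell$ contribute at most $2C_0\sum_{k>\ell}\kappa_+^k$ to each absolute row sum. Take $\ell$ large, then $\eta$ small, then the cube small. The normalized matrix is then within $1/2$ of the identity in the $\ell^\infty$ operator norm, throughout the cube and for all $n$. So $(t_{a_i})_i\mapsto(s(\omega_j,t))_j$ is injective with Jacobian bounded below. Fubini's theorem finishes the proof.
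\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:perturb}]
There is $C_1$, depending only on $F$ and $\varphi$, with the following property. For all large $n\geq\ell$ there is a grid of at most $e^{C_1n}$ pairs $(z,\sigma)$ in $\TT^2\times[-B-1,B+1]$, such that passing to the nearest grid point changes $\sigma$ and all slopes $s_{n+\ell}$ of preimages by at most $\kappa_+^n$. It also changes their weights by at most a factor $2$. This holds uniformly for maps near $F$.

Choose $p>2C_1/\eps$. Then choose $\ell$ so large that Lemma \ref{lem:indep} applies and that $p'=\ell+p(2\ell+1)$ satisfies
\[p'\max e^{S_\ell\varphi}<e^{\ell(P_*+\eps/2)}.\]
On a small cube this inequality also holds for $F_t$.

For $\omega\in F^{-n-\ell}z$, let $\bar e(\omega)$ be the maximum over the cube of $e^{S_n\varphi(\omega(t))}$, with the sum taken under $F_t$. We claim that on a small cube
\begin{equation}\label{eq:sup}
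\sum_\omega\bar e(\omega)\leq Ce^{n(P(\varphi)+\eps/2)}.
\end{equation}
For a small fixed $\delta$, the orbits of $\omega(t)$ and $\omega'(t')$ cannot stay $\delta$-close up to time $n+\ell$ unless $\omega=\omega'$. Indeed, close lifts of these orbits to $\RR^2$ would end at the same lift of $z$. Now take $n_2$ large and an $(n_2,\delta/4)$-spanning set for $F$ of total weight at most $e^{n_2(P(\varphi)+\eps/4)}$. For small $t$, its points $\delta/3$-shadow all $F_t$-orbits of length $n_2$. Code the maximizing orbits by sequences of these points. Distinct $\omega$ receive distinct codes, and \eqref{eq:sup} follows if $\delta$ is small.

Fix a grid pair $(z,\sigma)$. For $z'\in F^{-\ell}z$, let $X_{z'}(t)$ be the sum of $\bar e(\omega)$ over those $\omega\in F^{-n}z'$ with $|s(\omega,t)-\sigma|\leq3\kappa_+^n$. For points $z_1,\dots,z_p$ selected by Lemma \ref{lem:indep},
\[\EE\prod_iX_{z_i}\leq C\big(e^{n(P(\varphi)+\eps/2)}\kappa_+^n\big)^p\leq Ce^{np(P_*+\eps/2)}.\]
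So the probability that $p'$ of the $X_{z'}$ exceed $\frac12e^{n(P_*+\eps)}$ is at most $Ce^{-np\eps/2}$. This is summable over the grid and over $n$.

By the Borel--Cantelli lemma, the following holds for almost every $t$, all large $n$, and all $(z,\sigma)$. Fewer than $p'$ points $z'\in F_t^{-\ell}z$ satisfy
\[\sum_{\omega\in F_t^{-n}z'\cap\cT^1_{n+\ell}(z,\sigma)}e^{S_n\varphi(\omega)}>e^{n(P_*+\eps)}.\]
Each of these sums is at most $\Theta_n^1$. Hence $F_t$ satisfies
\[\Theta^1_{n+\ell}\leq e^{\ell(P_*+\eps/2)}\Theta^1_n+Ce^{n(P_*+\eps)}\]
for all large $n$, and so $\Pt(F_t,\varphi)\leq P_*+\eps$.
\end{proof}

\section{Circle Extensions and Their Conditional Measures}\label{sec:circle}

Let $F$ and $\varphi$ be as in Theorem \ref{thm:C}, with $P(\varphi)=0$. Analyticity is used only to verify \eqref{G}. The conclusions therefore also hold for smooth $\tau$, not cohomologous to a constant, whenever \eqref{G} holds.

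\subsection{The Pressure Gap}
For a sequence of past digits $w=(d_1,d_2,\dots)$, put $w_k=\sum_{i\leq k}d_iN^{i-1}$. The corresponding unstable slope is
\[\sigma_w(x)=\sum_{k\geq1}N^{-k}\tau'\big((x+w_k)/N^k\big).\]
The next lemma is a case of a theorem of Gao and Shen \cite{GS}. We include a short proof.

\begin{lemma}\label{lem:GS}
If $w\neq w'$, then $\sigma_w-\sigma_{w'}$ is not identically zero.
\end{lemma}

\begin{proof}
For integers $a$ not divisible by $N$, let $c(a)=\sum_{i\geq0}\hat\tau(aN^i)$. If all $c(a)$ vanished, the cohomological equation for $\tau-\int\tau$ would have an absolutely convergent Fourier series as a solution. So some $c(a)$ is nonzero. The function $\sigma_w$ is almost periodic on $\RR$, and its coefficient at the frequency $a/N^k$ is $2\pi\mathrm i\,aN^{-k}c(a)e^{2\pi\mathrm iaw_k/N^k}$. Thus $\sigma_w=\sigma_{w'}$ implies $N^k\mid a(w_k-w'_k)$ for all $k$. The $N$-adic integers are torsion-free, so $w=w'$.
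\end{proof}

\begin{proposition}
Condition \eqref{G} holds.
\end{proposition}

\begin{proof}
Suppose $\Pt(\varphi)=0$. Regard $x$ as a sequence of digits with first digit $d(x)$. Consider the map
\[\hat F(x,y,\sigma)=\big(F(x,y),(\sigma+\tau'(x))/N\big)\]
on the compact space where $|\sigma|\leq B$. The set $\hat F^{-n}(z,\sigma)$ is a copy of $\cT_n^B(z,\sigma)$. Take such a set of nearly maximal weight, give it the probability measure proportional to $e^{S_n\varphi}$, and average the first $n$ iterates of this measure. Let $\xi$ be a limit point as $n\to\infty$. It is $\hat F$-invariant. The conditional entropy $H(d\mid\hat F)$ is concave and upper semicontinuous in the measure, so the chain rule gives $H_\xi(d\mid\hat F)\geq-\int\varphi\,d\xi$. If $h_0$ is the entropy of the base projection of $\xi$, then
\[-\int\varphi\,d\xi\leq H_\xi(d\mid\hat F)\leq h_0\leq-\int\varphi\,d\xi,\]
where the last step is the variational principle. So equality holds, and $h_0>0$ because $\varphi$ is hyperbolic.

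In the natural extension we obtain $H(w_k\mid x,y,\sigma)=kh_0=H(w_k\mid x)$ for all $k$. Thus $w$ and $\sigma$ are independent given $x$. But $\sigma=\sigma_w(x)$, so $\sigma_w(x)$ is almost surely a function of $x$. This property passes to an ergodic component of the base measure with entropy $h_1>0$, and we now work with that component.

Let $w,w'$ be two pasts, conditionally independent given $x$. Then $\sigma_w(x)=\sigma_{w'}(x)$ almost surely, and the event $G=\{d_1\neq d_1'\}$ has positive probability. The mutual information satisfies
\[I(x;w_k,w_k')\leq2(H(w_k)-kh_1)=o(k).\]
By Lemma \ref{lem:GS}, the functions $\sigma_w-\sigma_{w'}$ with $d_1\neq d_1'$ form a compact family of nonzero holomorphic functions near $[0,1]$. Hence there is $r$ such that each set $\{|\sigma_w-\sigma_{w'}|\leq\epsilon\}$ is covered by boundedly many intervals of length $\epsilon^{1/r}$. Now $w_k$ determines $\sigma_w$ up to $O(N^{-k})$. So on $G$, the pair $(w_k,w_k')$ leaves boundedly many choices for the first $\lfloor k/r\rfloor$ digits of $x$. Conditioned on $G$, these digits therefore have entropy at most
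\[I(x;w_k,w'_k)/\operatorname{Prob}(G)+O(1)=o(k).\]
By the Shannon--McMillan--Breiman theorem this entropy is at least $(h_1-o(1))k/r$, a contradiction.
\end{proof}

\subsection{The Ruelle--Perron--Frobenius Theorem}
If $\xi$ is the equilibrium state of a H\"older potential on the base, then $\xi\times\Leb$ is weakly mixing for $F$. Otherwise $u(Nx)=e^{2\pi\mathrm i(l\tau(x)+a)}u(x)$ for some integer $l\neq0$, some real $a$, and some measurable $u$ of modulus $1$. By Liv\v sic theory \cite{PP} there is then a continuous solution. It has degree zero, and taking logarithms makes $\tau$ cohomologous to a constant.

In particular, some iterate of any ball is as dense as we wish. The inverse branches of $F^k$ are uniformly Lipschitz by \eqref{eq:inverse}, so $F$ is topologically exact. The same bound gives
\begin{equation}\label{eq:subexp}
\|\LL_\varphi^k\|_{C^{\alpha'}}\leq CkZ_k\leq e^{o(k)}\qquad(0<\alpha'\leq\alpha).
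\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:C}, parts (1) and (2)]
Since $J_n=1$, Theorem \ref{thm:qc} applies to $M=\LL_\varphi^n$. By Lemma \ref{lem:radius} and \eqref{eq:upper}, its spectral radius is $1$. Let $R$ be the spectral projection for the unit circle, and let $E$ be its range. By density there is a linear map $\iota\colon E\to C^\alpha$ with $R\iota=\mathrm{id}$.

For $v\in E$, the functions $M^k\iota (M|_E)^{-k}v$ converge to $v$ exponentially fast in $\BB$. Their $C^\alpha$ norms are $e^{o(k)}$ by \eqref{eq:subexp}. Applying \eqref{eq:interp} to successive differences shows that they converge exponentially fast in $C^0$, and hence in $C^{\alpha/2}$. So $E\subset C^{\alpha/2}$. Now \eqref{eq:interp} and \eqref{eq:subexp}, with exponent $\alpha/2$, give $\theta<1$ such that
\[\|M^k(u-Ru)\|_\infty\leq C\theta^k\|u\|_{C^\alpha}.\]

The series $\sum_kt^kM^k1$ has a pole at $t=1$, as in Lemma \ref{lem:radius}. Its leading coefficient in powers of $1-t$ is a nonzero function $h\geq0$ in $E$ with $Mh=h$. By exactness $h>0$. So the powers of $M$ are bounded on $C^0$, and $M|_E$ is diagonalizable.

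Let $v$ be continuous with $Mv=\zeta v$ and $|\zeta|=1$. If $|v/h|$ is maximal at $z$, then $v/h$ is constant on each set $F^{-kn}z$. These sets become dense, so $v/h$ is constant. Therefore $E=\mathbb Ch$ and $\LL_\varphi h=h$. Moreover $Ru=h\int u\,d\nu$ for a positive measure $\nu$, which we normalize to be a probability. This proves (1). Applying (1) with smaller H\"older exponents gives exponential decay of correlations for the invariant measure $\mu=h\nu$.

For uniqueness we use Ledrappier's argument \cite{Le}. The function $\mathsf g=e^\varphi h/(h\circ F)$ sums to $1$ over the preimages of any point. For an ergodic equilibrium state $\mu'$, inequality \eqref{eq:Liu} gives
\[0=h(\mu')+\int\varphi\,d\mu'\leq\int\log\frac{\mathsf g}{p_{\mu'}}\,d\mu'\leq\int\frac{\mathsf g}{p_{\mu'}}\,d\mu'-1\leq0.\]
So $p_{\mu'}=\mathsf g$ almost everywhere. Then $\int u\,d\mu'=\int h^{-1}\LL_\varphi^k(hu)\,d\mu'\to\int u\,d\mu$ for H\"older $u$, and $\mu'=\mu$.
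\end{proof}

\subsection{Conditional Measures}

\begin{proof}[Proof of Theorem \ref{thm:C}, part (3)]
The translations $T_t(x,y)=(x,y+t)$ commute with $F$. Let $H$ be the closed group of those $t$ for which $T_t$ preserves $\mu$. We use Furstenberg's classical argument: if $(x,y)$ and $(x,y')$ are both generic for $\mu$, then $y'-y\in H$. So almost every conditional measure is Haar measure on a coset of $H$.

If $\varphi$ is cohomologous to a function of $x$, then uniqueness gives $H=\TT$, that is, $\mu=\hat\mu\times\Leb$. Conversely, suppose $H=\TT$. The measure $\mu$ has full support by exactness, and $p_\mu=\mathsf g$. So $\mathsf g$ is invariant under every $T_t$, and $\varphi$ is cohomologous to $\log\mathsf g$, a function of $x$. In all other cases $H$ is therefore finite.

Finally, suppose $\hat\mu$ is the equilibrium state of a H\"older potential. Then $\hat\mu\times\Leb=\int(T_t)_*\mu\,dt$ is ergodic. This forces $\mu=\hat\mu\times\Leb$, and so $H=\TT$.
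\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} A.~Arbieto and E.~Cabezas, Existence and finiteness of equilibrium states for some partially hyperbolic endomorphisms, arXiv:2504.19312.
\bibitem{BCS} J.~Buzzi, S.~Crovisier and O.~Sarig, Measures of maximal entropy for surface diffeomorphisms, \emph{Ann. of Math.} 195 (2022).
\bibitem{BS} J.~Buzzi and O.~Sarig, Uniqueness of equilibrium measures for countable Markov shifts and multidimensional piecewise expanding maps, \emph{Ergodic Theory Dynam. Systems} 23 (2003).
\bibitem{CRH} P.~D.~Carrasco and F.~Rodriguez Hertz, Equilibrium states for center isometries, \emph{J. Inst. Math. Jussieu} 23 (2024).
\bibitem{CV} A.~Castro and P.~Varandas, Equilibrium states for non-uniformly expanding maps: decay of correlations and strong stability, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 30 (2013).
\bibitem{CPZ} V.~Climenhaga, Y.~Pesin and A.~Zelerowicz, Equilibrium measures for some partially hyperbolic systems, \emph{J. Mod. Dyn.} 16 (2020).
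\bibitem{DG} M.~Denker and M.~Gordin, Gibbs measures for fibred systems, \emph{Adv. Math.} 148 (1999).
\bibitem{DJ} S.~Dyatlov and L.~Jin, Dolgopyat's method and the fractal uncertainty principle, \emph{Anal. PDE} 11 (2018).
\bibitem{Fa} F.~Faure, Semiclassical origin of the spectral gap for transfer operators of a partially expanding map, \emph{Nonlinearity} 24 (2011).
\bibitem{GS} R.~Gao and W.~Shen, Low complexity of optimizing measures over an expanding circle map, arXiv:2206.05467.
\bibitem{Gh} M.~Ghezal, Finiteness of measures of maximal entropy for smooth saddle surface endomorphisms, arXiv:2511.12345.
\bibitem{H} G.~Hemenway, Equilibrium states for non-uniformly expanding skew products, arXiv:2304.02529.
\bibitem{K} A.~Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980).
\bibitem{Le} F.~Ledrappier, Principe variationnel et syst\`emes dynamiques symboliques, \emph{Z. Wahrsch. Verw. Gebiete} 30 (1974).
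\bibitem{Li} K.~Li, Thermodynamic formalism for partially hyperbolic endomorphisms with critical set, arXiv:2610.34068.
\bibitem{LOP} Y.~Lima, D.~Obata and M.~Poletti, Measures of maximal entropy for non-uniformly hyperbolic maps, arXiv:2405.04676.
\bibitem{Liu} P.-D.~Liu, Ruelle inequality relating entropy, folding entropy and negative Lyapunov exponents, \emph{Comm. Math. Phys.} 240 (2003).
\bibitem{MP} J.~C.~Mongez and M.~J.~Pacifico, Finite measures of maximal entropy for an open set of partially hyperbolic diffeomorphisms, arXiv:2401.02776.
\bibitem{NTW} Y.~Nakano, M.~Tsujii and J.~Wittsten, The partial captivity condition for U(1) extensions of expanding maps on the circle, \emph{Nonlinearity} 29 (2016).
\bibitem{N} S.~Newhouse, Continuity properties of entropy, \emph{Ann. of Math.} 129 (1989).
\bibitem{PP} W.~Parry and M.~Pollicott, The Liv\v sic cocycle equation for compact Lie group extensions of hyperbolic systems, \emph{J. London Math. Soc.} 56 (1997).
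\bibitem{RRTU} F.~Rodriguez Hertz, M.~A.~Rodriguez Hertz, A.~Tahzibi and R.~Ures, Maximizing measures for partially hyperbolic systems with compact center leaves, \emph{Ergodic Theory Dynam. Systems} 32 (2012).
\bibitem{SV} R.~Spatzier and D.~Visscher, Equilibrium measures for certain isometric extensions of Anosov systems, \emph{Ergodic Theory Dynam. Systems} 38 (2018).
\bibitem{T05} M.~Tsujii, Physical measures for partially hyperbolic surface endomorphisms, \emph{Acta Math.} 194 (2005).
\bibitem{T08} M.~Tsujii, Decay of correlations in suspension semi-flows of angle-multiplying maps, \emph{Ergodic Theory Dynam. Systems} 28 (2008).
\end{thebibliography}

\end{document}
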